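\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ol}{\overline}
\newcommand{\Ar}{\mathrm{Ar}}
\newcommand{\Fal}{\mathrm{Fal}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
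\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{uncor}{Corollary}
\newtheorem*{unq}{Question}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{section}
\title{Arithmetic surfaces beyond the Bogomolov--Miyaoka--Yau line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the Arakelov-theoretic Chern numbers of Shimura curves over totally real fields of growing discriminant.
It follows that the slope $c_1^2/c_2$ of arithmetic surfaces can tend to $4$, even with good reduction everywhere.
In particular, no error term linear in the genus repairs the arithmetic Bogomolov--Miyaoka--Yau inequality proposed by Parshin.
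\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the \emph{geography of arithmetic surfaces}, that is, the linear inequalities satisfied by their Chern numbers in the sense of \emph{Arakelov theory}.
We show that in large genus it differs from the geography of complex surfaces already at leading order.

\ssec{Overview}

We aim to decide whether the constants of the Bogomolov--Miyaoka--Yau inequality remain correct over number fields.

\sssec{}
A complex surface of general type satisfies $c_1^2\le 3c_2$.
Parshin proposed the same inequality for arithmetic surfaces (\cite{Pa,ZP}), and Bost--Mestre--Moret-Bailly found that its literal form fails in genus $2$ (\cite{BMM}).

That computation does not tell whether the slope $3$ is at fault.
Arithmetic Chern numbers depend on normalizations at the infinite places, and a change of normalization shifts them by a term linear in the genus.
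Such a term absorbs any finite list of counterexamples.

\sssec{}
We prove that the slope itself is wrong. There are two main results.
\begin{enumerate}
\item There are sequences of arithmetic surfaces with $c_1^2/c_2\to 4$, whatever the normalization.
They can be taken smooth over rings of integers (Theorem \ref{thm:smooth}), or defined over real quadratic fields with a single bad fiber (Theorem \ref{thm:quadratic}).
\item Over the fixed field $\Q$, the difference $c_1^2-3c_2$ is not bounded above by any multiple of the genus (Theorem \ref{thm:Q}).
\end{enumerate}

\ssec{Basic notation}

\sssec{}
Let $K$ be a number field, and $d_K$ the absolute value of its discriminant.
By an \emph{arithmetic surface} over $K$ we mean the minimal regular model $\cX\to\Spec\cO_K$, assumed to be semistable, of a smooth projective geometrically connected curve of genus $g\geq 2$.
For $\sigma:K\to\C$, we write $X_\sigma$ for the associated Riemann surface.

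\sssec{}
Let $\omega^2=\omega^2(\cX)$ be the self-intersection of $\omega_{\cX/\cO_K}$, equipped with the Arakelov metric (\cite{Ar}). Put
$$
\delta=\delta(\cX):=\sum_{\fp} n_{\fp}\log N\fp+\sum_{\sigma:K\to\C}\delta_{\Fal}(X_\sigma),
$$
where $n_\fp$ is the number of nodes of the geometric fiber at $\fp$ and $\delta_\Fal$ is the delta invariant of Faltings (\cite{Fa}).

\sssec{}
For a complex surface fibered over a curve of genus $q$, one has $c_1^2=\omega^2+2(2g-2)(2q-2)$ and $c_2=\delta+(2g-2)(2q-2)$.
The arithmetic counterpart of $2q-2$ is $\log d_K$, so we set
$$
c_1^2(\cX):=\omega^2+2(2g-2)\log d_K,\qquad c_2(\cX):=\delta+(2g-2)\log d_K .
$$

\ssec{The arithmetic Bogomolov--Miyaoka--Yau inequality}

\sssec{}
In this notation, the inequality $c_1^2\le 3c_2$ takes the form given in \cite{ZP}:
$$
\omega^2\le 3\delta+(2g-2)\log d_K.
$$
Parshin and Moret-Bailly showed that bounds of this shape, even with other constants, imply an effective Mordell theorem and a form of the $abc$ conjecture (\cite{Pa,MB}).
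Consider then the inequality
\begin{equation}\label{eq:BMY}
\omega^2\le a_1\,\delta+a_2\,(2g-2)\log d_K+a_3\,g\,[K:\Q].
\end{equation}
Rescaling the metrics that enter $\omega^2$ and $\delta$ affects only $a_3$.
Thus the part of Parshin's proposal that is independent of conventions reads as follows.

\begin{unq}
Is there a constant $a_3$ such that \eqref{eq:BMY} holds for all arithmetic surfaces with $(a_1,a_2)=(3,1)$?
Failing that, is there one for $(a_1,a_2)=(3+\varepsilon,1+\varepsilon)$, for each $\varepsilon>0$?
\end{unq}

\begin{rmk}\label{rmk:known}
The earlier results closest to this question are these:
\begin{itemize}
\item the literal inequality, with no third term, is false (\cite{BMM});
\item over function fields of characteristic $p$, the inequality fails after pulling back by Frobenius (\cite{Sz}), an operation that is not available over number fields;
\item for $X_0(N)$ with $N$ squarefree and prime to $6$, one has $\omega^2\sim 3g\log N$ and $\delta\sim g\log N$, by Abbes--Ullmo, Michel--Ullmo and Jorgenson--Kramer (\cite{AU,MU,JK}). To first order, these curves lie on the line $c_1^2=3c_2$;
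\item second-order terms for modular curves are computed in the recent preprint \cite{Mod1};
\item the stable self-intersection of $X_0(p^2)$ is computed by Banerjee--Chaudhuri in \cite{BC}, and that of $X_0(p^r)$ in \cite{Mod2}. The semistable models used there have bad fibers above $p$ and live over fields of growing degree.
\end{itemize}
As far as we know, the question has not been answered in these works or elsewhere.
\end{rmk}

\ssec{Main results}

\sssec{}
Both parts of the question have a negative answer. All implied constants below are absolute.

\begin{mainthm}\label{thm:smooth}
There is a sequence of number fields $K$ and of \emph{smooth} arithmetic surfaces $\cX\to\Spec\cO_K$, with $g\to\infty$, such that
$$
\omega^2=2(2g-2)\log d_K+O(g[K:\Q]),\qquad \delta=O(g[K:\Q]),\qquad \frac{\log d_K}{[K:\Q]}=\frac29\log g+O(1).
$$
In particular, $c_1^2(\cX)/c_2(\cX)\to 4$.
\end{mainthm}

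\sssec{}
We have no control on the degrees of the fields in Theorem \ref{thm:smooth}. If one bad fiber is allowed, degree $2$ is enough.

\begin{mainthm}\label{thm:quadratic}
For every large prime $r\equiv 1\pmod{52}$, there is an arithmetic surface $\cX$ over $\Q(\sqrt r)$, smooth outside one prime of norm $13$, such that
$$
\omega^2=2(2g-2)\log r+O(g),\qquad \delta=O(g),\qquad g\asymp r^{3/2}.
$$
In particular, $c_1^2(\cX)/c_2(\cX)\to 4$ as $r\to\infty$.
\end{mainthm}

\sssec{}
The two theorems above leave room for an error term $O(g)$ whose constant depends on $K$. With the coefficient $a_1=3$, this is excluded too.

\begin{mainthm}\label{thm:Q}
There is a sequence of arithmetic surfaces over $\Q$, with $g\to\infty$ and $\delta>0$, such that
$$
\omega^2-3\delta=4g\log\log g+O(g).
$$
\end{mainthm}

\noindent
Inserting these estimates in \eqref{eq:BMY}, we obtain:

\begin{uncor}
If \eqref{eq:BMY} holds for all arithmetic surfaces, then $a_1>3$ and $a_2\ge 2$.
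The bound $a_2\geq 2$ is already forced by the smooth arithmetic surfaces, and also by those over real quadratic fields.
\end{uncor}

\begin{rmk}
We do not decide whether \eqref{eq:BMY} holds with some larger constants.
Nor do we exclude the version in which $a_3g$ is replaced by an arbitrary function $\phi(g)$; Theorem \ref{thm:quadratic} only shows that this requires
$$
\limsup_{g\to\infty}\frac{\phi(g)}{g\log g}\ge\frac23(2-a_2).
$$
The Diophantine applications use curves of bounded genus, and our results say nothing against them.
\end{rmk}

\ssec{The method}

\sssec{}
The surfaces of Theorems \ref{thm:smooth} and \ref{thm:quadratic} are Shimura curves of maximal level. We let the \emph{totally real field} $F$ vary, and not the level.
The essential input is Yuan's formula for the self-intersection of the Hodge bundle (\cite{Yu}), whose main term $-\zeta_F'(-1)/\zeta_F(-1)$ equals $\log d_F+O(1)$.

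\sssec{}
Two steps separate this formula from the Chern numbers.
First, we pass from the hyperbolic metric to the Arakelov metric and bound $\delta_\Fal$.
Here we follow the approach of Jorgenson--Kramer (\cite{JK}), adapted to surfaces that do not cover a fixed one and to metrics that are not quite hyperbolic.
Second, the curves with good reduction everywhere have elliptic points, so that the Hodge bundle is not the dualizing sheaf.
We show that these points are sparse, and we control their contribution by the height formula of Yuan--Zhang (\cite{YZ}).

\sssec{}
Theorem \ref{thm:Q} is a simpler complement, in which we vary the level of a Shimura curve over $\Q$.
The local computation is parallel to the one for $X_0(N)$ in \cite{AU}. The sum $\sum_{p\mid N}\frac{\log p}{p+1}$ that it produces also appears, for modular curves, in \cite{Mod1}.

\ssec{Structure of the paper}

\begin{itemize}
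\item Section \ref{sec:prelim} collects the facts we use on arithmetic intersection numbers and on Shimura curves.
\item Section \ref{sec:analysis} bounds the Arakelov metric and $\delta_\Fal$ for surfaces with bounded geometry and a spectral gap.
\item Section \ref{sec:families} introduces two families of Shimura curves and describes their fibers at all places.
\item Section \ref{sec:proofs} contains the proofs of Theorems \ref{thm:smooth} and \ref{thm:quadratic}.
\item Section \ref{sec:Q} contains the proof of Theorem \ref{thm:Q}.
\end{itemize}

\section{Preliminaries and notation}\label{sec:prelim}

Nothing in this section is new. We record the statements in the form in which they will be applied.

\ssec{Arithmetic intersection numbers}

\sssec{}
For hermitian $\Q$-line bundles $\ol L_1,\ol L_2$ on an arithmetic surface over $K$, we denote by $\pair{\ol L_1}{\ol L_2}$ their intersection number \emph{divided by} $[K:\Q]$.
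This pairing is invariant under finite extension of $K$. Tensor products are written additively.

\sssec{}
If $\ol L{}'$ is obtained from $\ol L$ by multiplying the norm by $e^{-f}$, then
\begin{equation}\label{eq:change}
\pair{\ol L{}'}{\ol L{}'}-\pair{\ol L}{\ol L}=\frac1{[K:\Q]}\sum_\sigma\int_{X_\sigma}f\,\bigl(c_1(\ol L)+c_1(\ol L{}')\bigr).
\end{equation}
If $Q$ is a section and $\ol Q$ is the line bundle $\cO(Q)$ with a smooth metric, then
\begin{equation}\label{eq:section}
\pair{\ol L}{\ol Q}=\frac1{[K:\Q]}\Bigl(\widehat{\deg}\,(\ol L|_Q)-\sum_\sigma\int_{X_\sigma}\log\|1_Q\|\;c_1(\ol L)\Bigr),
\end{equation}
where $1_Q$ is the canonical section.
Finally, the Hodge index theorem of Faltings and Hriljac (\cite{Fa}) gives $\pair{\ol L}{\ol L}\le0$ whenever $L$ has degree zero on the generic fiber.

\ssec{Shimura curves}

Our references are \cite[\S1.1]{Yu} and \cite[\S4]{YZ}.

\sssec{}
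Let $F$ be a totally real field of degree $n\ge2$ and discriminant $D$.
Let $\Sigma$ be a finite set of places of odd cardinality that contains all the infinite places, and let $\Sigma_f$ be its finite part.
Let $\BB$ be the quaternion algebra over the ad\`eles of $F$ ramified exactly at $\Sigma$.
Choose a maximal order $\widehat{\cO}\subset\BB_f$, and put $U=\widehat\cO^\times$ and $U(N)=U\cap(1+N\widehat\cO)$.

\sssec{}\label{sssec:unif}
The Shimura curve $X_U$ is a connected smooth projective curve over $F$. At a real place $\tau$ one has
$$
X_{U,\tau}(\C)=B(\tau)^\times\backslash\,\HH^{\pm}\times\BB_f^\times/U,
$$
where $B(\tau)$ is the quaternion algebra over $F$ ramified exactly at $\Sigma\smallsetminus\{\tau\}$. The same holds for $U(N)$.

The field of constants of $X_U$ is the narrow Hilbert class field $H$ of $F$, and the reduced norm identifies the set of geometric components with the narrow class group (\cite[\S1]{Ca}).
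We regard $X_U$ as a geometrically connected curve over $H$, of genus $g$. Since $\cO_H$ is \'etale over $\cO_F$,
\begin{equation}\label{eq:disc}
\frac{\log d_H}{[H:\Q]}=\frac{\log D}{n}.
\end{equation}

\sssec{}
The \emph{Hodge bundle} is the $\Q$-line bundle
$$
L_U=\omega_{X_U}+\sum_Q\bigl(1-e_Q^{-1}\bigr)Q,
$$
where $Q$ runs over the elliptic points and $e_Q$ is the order of $Q$.
Let $v$ be its degree over $H$. The hyperbolic area of each complex component is $2\pi v$.
If the totally positive units of $F$ are squares, the classical volume formula (\cite[Chapitre IV]{Vi1}) gives
\begin{equation}\label{eq:volume}
v=\frac{4\,D^{3/2}\,\zeta_F(2)}{(4\pi^2)^n}\prod_{\fq\in\Sigma_f}(N\fq-1).
\end{equation}

\sssec{}\label{sssec:models}
Let $N\ge3$ be prime to $\Sigma_f$.
By the work of Carayol and of \v Cerednik--Drinfeld (\cite{Ca,BZ}; see \cite[\S4.2]{YZ}), the curve $X_{U(N)}$ has a regular projective semistable model $\cY_N$ over $\cO_F[1/N]$.
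It is smooth outside $\Sigma_f$, and its fibers at $\Sigma_f$ are stable curves.

The quotients of the $\cY_N$ by $U/U(N)$ glue to a normal projective model $\cX_U$ of $X_U$ over $\cO_F$. We write $\pi_N:\cY_N\to\cX_U[1/N]$ for the projection.
The Hodge bundle has a canonical extension $\cL$ to $\cX_U$.
If $X_{U(N)}$ has no elliptic points, the identification $\pi_N^*L_U=\omega_{X_{U(N)}}$ extends to
\begin{equation}\label{eq:hodge}
\pi_N^*\cL=\omega_{\cY_N/\cO_F[1/N]}.
\end{equation}

\sssec{}
Let $\ol\cL$ denote $\cL$ with the Petersson metric, given by $\|dw\|=2\operatorname{Im}w$ on $\HH$.
At the elliptic points this metric is only continuous. It becomes smooth on any finite cover $X_{U(N)}$ without elliptic points, so \eqref{eq:change} applies to it by the projection formula.

\ssec{Two height formulas}

In the following statements, arithmetic degrees are taken over $\Z$ and are not normalized, while geometric degrees are taken over $F$.

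\begin{thm}[{Yuan, \cite[Theorem 1.1]{Yu}}]\label{thm:yuan}
One has
$$
\frac{\widehat\deg\bigl(\hat c_1(\ol\cL)^2\bigr)}{2\deg_F L_U}=-\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac n2+\sum_{\fq\in\Sigma_f}\frac{3N\fq-1}{4(N\fq-1)}\log N\fq .
$$
\end{thm}

\begin{thm}[{Yuan--Zhang, \cite[Theorem 1.7]{YZ}, \cite[Theorem 1.2]{Yu}}]\label{thm:YZ}
Let $E\subset B(\tau)$ be a totally imaginary quadratic extension of $F$, with fixed point $w_0\in\HH$, such that no finite place ramifies both in $E$ and in $\BB$.
Let $P=[w_0,b]$, where $b\in\BB_f^\times$ satisfies $\widehat\cO_E^\times\subset bUb^{-1}$, and let $\mathcal P$ be the closure of $P$ in $\cX_U$. Then
$$
\frac{\widehat\deg(\ol\cL|_{\mathcal P})}{[F(P):F]}=-\frac{L'(0,\eta)}{L(0,\eta)}+\frac12\log\frac{d_\BB}{d_{E/F}} .
$$
Here $L(s,\eta)=\zeta_E(s)/\zeta_F(s)$, $d_\BB=\prod_{\fq\in\Sigma_f}N\fq$, and $d_{E/F}$ is the norm of the relative discriminant.
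\end{thm}

\noindent
The cited statement is the case $b=1$. The general case follows by applying it to $bUb^{-1}$ and translating by $b$.

\section{Arakelov invariants in bounded families}\label{sec:analysis}

This section is purely analytic. It shows that bounded geometry and a spectral gap keep all archimedean corrections linear in the genus.

\ssec{Bounded families}

\sssec{}
Let $M$ be a compact connected Riemann surface of genus $g\ge2$ with a smooth conformal metric $ds_0^2$.
We write $d(x,y)$ for the distance, $dA$ for the area form, $A$ for the total area and $\kappa$ for the Gaussian curvature.
Let $\Delta\geq0$ be the Laplacian, $\lambda_1$ its first positive eigenvalue and $k_t(x,y)$ its heat kernel.

To a conformal metric $e^{2\varphi}|dz|^2$ we attach the norm $\|dz\|=e^{-\varphi}$ on $\omega_M$.
Its first Chern form is $-\kappa\,dA/2\pi$.

\begin{defn}\label{def:bounded}
A family of pairs $(M,ds_0^2)$ is \emph{bounded} if the following conditions hold uniformly in the family:
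\begin{enumerate}
\item[(a)] every point is the center of a holomorphic chart onto the unit disc in which $ds_0^2=e^{2\varphi}|dz|^2$, with $\|\varphi\|_{C^j}\ll_j1$ for every $j\ge0$;
\item[(b)] $A\ll g$;
\item[(c)] $\lambda_1\gg1$.
\end{enumerate}
\end{defn}

\noindent
In the rest of this section, implied constants depend only on those in (a)--(c).
By (a) we have $\kappa=O(1)$, so (b) and the Gauss--Bonnet formula give $A\asymp g$.

\sssec{}
Condition (a) bounds the injectivity radius from below, and the curvature and its derivatives from above.
Under such bounds the small-time expansion of the heat kernel is uniform: the parametrix is local, and the remainder is controlled by the Gaussian estimates of \cite{CLY,CGT}.
Thus there is $r_0\gg1$ such that, for $0<t\le1$ and $d=d(x,y)\le r_0$,
\begin{equation}\label{eq:small}
k_t(x,y)=\frac{e^{-d^2/4t}}{4\pi t}\bigl(u_0(x,y)+t\,u_1(x,y)\bigr)+O(t),
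\end{equation}
with $u_0=1+O(d^2)$, $u_1=O(1)$ and $u_1(x,x)=\kappa(x)/3$.
For $t\ge1$, the spectral expansion and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:large}
\Bigl|k_t(x,y)-\frac1A\Bigr|\le e^{-\lambda_1(t-1)}\,k_1(x,x)^{1/2}\,k_1(y,y)^{1/2}\ll e^{-\lambda_1(t-1)} .
\end{equation}

\ssec{The Arakelov metric}

\sssec{}
Let $\alpha_1,\dots,\alpha_g$ be an orthonormal basis of $H^0(M,\omega_M)$ for the product $\frac i2\int\alpha\wedge\bar\beta$, and put $\mu=\frac{i}{2g}\sum\alpha_j\wedge\bar\alpha_j$.
Let $g_\Ar(x,y)$ be the Green function of $\mu$, with singularity $\log|z(x)-z(y)|$ and with mean zero against $\mu$.
The Arakelov norm is
$$
\|dz\|_\Ar(x)=\lim_{y\to x}|z(y)-z(x)|\,e^{-g_\Ar(x,y)},
$$
and its first Chern form is $(2g-2)\mu$ (\cite{Ar}).
Define $u:M\to\mathbb R$ by $\|\cdot\|_\Ar=e^{-u}\|\cdot\|_0$. Equivalently, $ds_\Ar^2=e^{2u}ds_0^2$.

\begin{prop}\label{prop:metric}
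In a bounded family, $u=O(1)$ and $\Delta u=O(1)$.
\end{prop}

\begin{proof}
Write $\mu=(b/g)\,dA$.
Then $b(x)$ is the maximum of the density of $\frac i2\alpha\wedge\bar\alpha$ at $x$, over all holomorphic forms $\alpha$ of norm one.
The mean value inequality in the chart centered at $x$ gives $b=O(1)$.

Next, consider the Green function of $ds_0^2$,
$$
G(x,y)=\int_0^\infty\Bigl(k_t(x,y)-\frac1A\Bigr)dt .
$$
By \eqref{eq:large}, the range $t\ge1$ contributes $O(1)$.
By \eqref{eq:small}, the range $t\le1$ contributes $-\frac1{2\pi}\log d(x,y)+O(1)$ when $d(x,y)\le r_0$. Hence
$$
\rho(x):=\lim_{y\to x}\Bigl(G(x,y)+\frac1{2\pi}\log d(x,y)\Bigr)=O(1).
$$
The function $\psi(x)=\int G(x,y)\,\mu(y)$ is $O(1)$ as well.
Indeed, for $t\le1$ we have $0\le\int k_t(x,y)\mu(y)\le\sup b/g$, and for $t\ge1$ we use \eqref{eq:large}.

Comparing Laplacians and means, we find
$$
g_\Ar(x,y)=-2\pi\Bigl(G(x,y)-\psi(x)-\psi(y)+\int\psi\,\mu\Bigr).
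$$
Therefore
$$
u(x)=\lim_{y\to x}\bigl(g_\Ar(x,y)-\log d(x,y)\bigr)=-2\pi\Bigl(\rho(x)-2\psi(x)+\int\psi\,\mu\Bigr)=O(1).
$$
Finally, the Chern form of the Arakelov norm gives $\kappa+\Delta u=-2\pi(2g-2)\,b/g$, so that $\Delta u=O(1)$.
\end{proof}

\ssec{The delta invariant}

\sssec{}
For a smooth conformal metric on $M$, put $\mathcal D(ds^2)=\log\bigl({\det}'\Delta/\mathrm{Area}\bigr)$, with the zeta-regularized determinant.
We use two known formulas. First, there are absolute constants $\beta_0,\beta_1$ such that
\begin{equation}\label{eq:boson}
\delta_\Fal(M)=-6\,\mathcal D(ds^2_\Ar)+\beta_0+\beta_1g,
\end{equation}
see \cite{So,We,JK}. Second, Polyakov's formula (\cite[\S1]{OPS}) states that
\begin{equation}\label{eq:polyakov}
\mathcal D(e^{2u}ds_0^2)=\mathcal D(ds_0^2)-\frac1{12\pi}\int_M\bigl(u\,\Delta u+2\kappa u\bigr)\,dA .
\end{equation}

\begin{prop}\label{prop:delta}
In a bounded family, $\delta_\Fal(M)=O(g)$.
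\end{prop}

\begin{proof}
By Proposition \ref{prop:metric}, the integral in \eqref{eq:polyakov} is $O(g)$. Also $\log A=O(g)$.
In view of \eqref{eq:boson}, we only need to bound $\log\det'\Delta=-\zeta'(0)$, where $\zeta$ is the spectral zeta function of $ds_0^2$.

Let $\theta(t)=\int k_t(x,x)\,dA$. By \eqref{eq:small} and \eqref{eq:large},
$$
\theta(t)-1=\frac A{4\pi t}-\frac{g+2}3+O(gt)\quad(t\le1),\qquad \theta(t)-1\ll g\,e^{-\lambda_1(t-1)}\quad(t\ge1).
$$
Taking the Mellin transform, we get
$$
\Gamma(s)\zeta(s)=\frac A{4\pi(s-1)}-\frac{g+2}{3s}+h(s),
$$
where $h$ is holomorphic for $\operatorname{Re}s>-1$ and $h(0)=O(g)$.
Since $1/\Gamma(s)=s+O(s^2)$, it follows that $\zeta'(0)=O(g)$.
\end{proof}

\section{Two families of Shimura curves}\label{sec:families}

We now choose the data $(F,\Sigma)$, and we study the resulting curves first at the infinite places and then at the finite ones.

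\ssec{The fields}

\sssec{The cubic family}
Let $a\ge1$ be an integer such that $f=a^2+3a+9$ is squarefree. There are infinitely many such $a$, by the elementary sieve for quadratic polynomials. Note that $f$ is prime to $6$.
Let $F$ be the splitting field of
$$
x^3-ax^2-(a+3)x-1 .
$$
This is a cyclic cubic field of conductor $f$ and discriminant $D=f^2$ (\cite{Sh}).
We take for $\Sigma$ the set of its three real places.

The roots of the polynomial are units, and their signatures are the cyclic permutations of $(+,-,-)$.
Together with $-1$, they generate all eight signatures.

\sssec{The quadratic family}
Let $r\equiv1\pmod{52}$ be prime and let $F=\Q(\sqrt r)$, so that $D=r$.
The prime $13$ splits in $F$. We take for $\Sigma$ the two real places and one prime $\fq$ above $13$.
By genus theory the narrow class number of $F$ is odd, so $F$ has units of all signatures.

\sssec{}
From now until the end of Section \ref{sec:proofs}, the pair $(F,\Sigma)$ belongs to one of these families and $D$ is large.
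In both cases, totally positive units are squares, the primes $2$ and $3$ are unramified in $F$, and $v\asymp D^{3/2}$ by \eqref{eq:volume}.

\ssec{The complex fibers}

\sssec{}
Fix $\sigma:H\to\C$ above a real place $\tau$, and put $B=B(\tau)$. This is a division algebra, split at $\tau$ and ramified at the other real places.
The surface $X_\sigma$ is the quotient of $\HH$ by the units of totally positive reduced norm in a maximal order $\cO=B\cap b\widehat\cO b^{-1}$.
As totally positive units of $F$ are squares, this group is $\cO_F^\times\cdot\cO^1$, where $\cO^1$ consists of the elements of reduced norm one.
Hence $X_\sigma=\cO^1\backslash\HH$.

\begin{lem}\label{lem:traces}
Put $T=\frac12D^{1/4}-2$ and assume that $T>2$.
\begin{enumerate}
\item Every hyperbolic element of $\cO^1$ has trace at least $T$ in absolute value.
\item Every elliptic element of $\cO^1$ has trace $0$ or $\pm1$. In the quadratic family there are no elliptic elements.
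\item If two elliptic elements have distinct fixed points at distance $d$, then $2\cosh d\ge T$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma\in\cO^1$ and $t=\trd\gamma\in\cO_F$. We view $t$ as a real number through $\tau$.
Its conjugates at the other real places lie in $[-2,2]$. In particular, $|t|\le2$ if $t\in\Z$.
If $t\notin\Z$, then $t$ generates $F$, so the discriminant of its minimal polynomial is at least $D$.
This discriminant is at most $16(|t|+2)^4$, whence $|t|\ge T$.
This proves (1) and the first assertion of (2).

An elliptic element therefore generates $F(\sqrt{-1})$ or $F(\sqrt{-3})$.
In the quadratic family both extensions split at $\fq$, because $F_\fq=\Q_{13}$ contains the twelfth roots of unity. So neither embeds in $B$.

Let $\gamma,\gamma'$ be as in (3), with traces $t,t'\in\Z$.
They do not commute, so $1,\gamma,\gamma',\gamma\gamma'$ is an $F$-basis of $B$.
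Suppose that $\trd(\gamma\gamma')\in\Z$. The relations
$$
\gamma^2=t\gamma-1,\qquad\gamma'^2=t'\gamma'-1,\qquad\gamma\gamma'+\gamma'\gamma=t\gamma'+t'\gamma+\trd(\gamma\gamma')-tt'
$$
show that the $\Q$-span $B_0$ of this basis is an algebra, with $B=B_0\otimes_\Q F$.
Then $B$ has the same invariant at all real places, which is false.
Hence $|\trd(\gamma\gamma')|\ge T$.
On the other hand, the product of two rotations with centers at distance $d$ has trace of the form $2\cos\vartheta\cos\vartheta'\pm2\sin\vartheta\sin\vartheta'\cosh d$. This is at most $2\cosh d$ in absolute value.
\end{proof}

\begin{cor}\label{cor:sparse}
Let $m$ be the number of elliptic points of $X_\sigma$. Then
$$
g\asymp D^{3/2},\qquad m\ll g\,D^{-1/8},\qquad v=2g-2+O(m).
$$
\end{cor}

\begin{proof}
Define $d_0$ by $2\cosh d_0=T$.
By Lemma \ref{lem:traces}, the open discs of radius $d_0/2$ around the elliptic fixed points in $\HH$ are disjoint.
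They project onto $m$ disjoint cones in $X_\sigma$, each of area at least $\frac{2\pi}3(\cosh(d_0/2)-1)\gg D^{1/8}$.
Thus $m\ll vD^{-1/8}$.
The remaining claims follow from $v=2g-2+\sum_Q(1-e_Q^{-1})$ and $v\asymp D^{3/2}$.
\end{proof}

\sssec{}\label{sssec:smoothing}
For $e\in\{2,3\}$, let $C_e$ be the quotient of the Poincar\'e disc by the rotations of order $e$.
It is a disc with coordinate $z$ equal to the $e$-th power of the original one. In this coordinate, the density of the hyperbolic metric tends to infinity at the vertex.
Choose, independently of $F$, a smooth rotation-invariant conformal metric on $C_e$ that is everywhere at most the hyperbolic one, and equal to it at distance $\ge1$ from the vertex.

By Lemma \ref{lem:traces}, the neighborhoods of radius $3$ of the elliptic points of $X_\sigma$ are disjoint, and each is isometric to the corresponding part of $C_2$ or $C_3$.
Replacing the hyperbolic metric by the chosen one in each of them, we obtain a smooth conformal metric $ds_0^2$ on $X_\sigma$.

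\begin{prop}\label{prop:bounded}
As $F$ and $\sigma$ vary, the pairs $(X_\sigma,ds_0^2)$ form a bounded family.
\end{prop}

\begin{proof}
At distance at most $2$ from an elliptic point, condition (a) holds because there are only two local models.
A point of $\HH$ at distance more than $2$ from all elliptic fixed points is moved by a distance $\gg1$ by every element of $\cO^1\smallsetminus\{\pm1\}$, by parts (1) and (2) of Lemma \ref{lem:traces}.
Its image is therefore the center of an embedded hyperbolic disc of fixed radius, which gives (a) there.

Condition (b) follows from $A\le2\pi v$ and Corollary \ref{cor:sparse}.

For (c), recall that the hyperbolic Laplacian of $\cO^1\backslash\HH$ has $\lambda_1\ge3/16$. This is a consequence of the theorems of Jacquet--Langlands and Gelbart--Jacquet, see \cite{Vi2}.
The Dirichlet integral is conformally invariant, and $dA\le dA_{\mathrm{hyp}}$. So every smooth function $h$ on $X_\sigma$ satisfies
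$$
\inf_{c\in\C}\int|h-c|^2\,dA\le\inf_{c\in\C}\int|h-c|^2\,dA_{\mathrm{hyp}}\le\frac{16}3\int|dh|^2\,dA ,
$$
and $\lambda_1\geq3/16$ for $ds_0^2$ too.
\end{proof}

\ssec{The integral models}

\sssec{}
Being normal, $\cX_U$ is a scheme over $\cO_H$.
Since $\cO_H$ is \'etale over $\cO_F$, smoothness and dualizing sheaves over the two bases agree.
Let $\cR$ be the horizontal $\Q$-divisor on $\cX_U$ with generic fiber $\sum_Q(1-e_Q^{-1})Q$. It vanishes in the quadratic family.

\begin{lem}\label{lem:CM}
Let $\gamma\in\cO^1$ be elliptic and $E=F(\gamma)$. Then $\cO\cap E=\cO_E=\cO_F\oplus\cO_F\gamma$.
Moreover, $X_{U(N)}$ has no elliptic points for $N\ge3$.
\end{lem}

\begin{proof}
The ring $\Z[\gamma]$ is the ring of integers of $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$, and its discriminant is prime to $D$. This gives the first claim.
An elliptic point of $X_{U(N)}$ would come from an element $\epsilon\gamma\in1+N\cO$, for some $\cO$ and $\gamma$ as above and some $\epsilon\in\cO_F^\times$.
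Then $\epsilon\gamma-1\in N\cO_E$, so $\epsilon\in N\cO_F$, which is absurd.
\end{proof}

\begin{prop}\label{prop:smooth}
Outside $\Sigma_f$, the model $\cX_U$ is smooth and $\cL=\omega_{\cX_U/\cO_H}+\cR$.
\end{prop}

\begin{proof}
It is enough to work over $\cO_F[1/N]$ for $N=3$ and $N=5$.
The quotient of a smooth relative curve over a regular base by a finite group is smooth (\cite[Notes on Chapters 8 and 10]{KM}). Hence $\cX_U$ is smooth wherever $\cY_N$ is.

An automorphism of a smooth proper curve of genus $\ge2$ over a discrete valuation ring is trivial as soon as it is trivial on the special fiber (\cite[Theorem 1.11]{DM}).
So $\pi_N$ is \'etale at the generic points of the smooth fibers, and its ramification divisor is horizontal.
The Hurwitz formula on the generic fiber then gives $\omega_{\cY_N}=\pi_N^*(\omega_{\cX_U}+\cR)$.
We conclude by \eqref{eq:hodge}, which applies by Lemma \ref{lem:CM}.
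\end{proof}

\begin{prop}\label{prop:13}
In the quadratic family, $\cX_U$ is a stable curve and $\cL=\omega_{\cX_U/\cO_H}$.
Its minimal resolution is an arithmetic surface, whose dualizing sheaf is the pullback of $\cL$ and whose geometric fibers have $O(g)$ nodes.
\end{prop}

\begin{proof}
Only the prime $\fq$ needs attention. Let $R$ be the completed strict henselization of $\cO_F$ at $\fq$.
Let $G$ be the image of $U/U(3)=\mathrm{GL}_2(\cO_F/3)$ in the automorphism group of $\cY_3$.
Its order divides $48^2$ or $5760$, so it is bounded and invertible in $R$.
As $X_U$ has no elliptic points, $G$ acts freely on the generic fiber.

Consider the stabilizer of a closed point of $\cY_3\otimes R$. Its action on the completed local ring can be linearized.
At a smooth point the ring is $R[[z]]$, and the section $z=0$ is fixed, so the stabilizer is trivial.
At a node the ring is $R[[z,w]]/(zw-13)$. An element exchanging the branches would exchange $z$ and $w$ in suitable coordinates, and would fix the horizontal curve $z=w$.
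So the stabilizer is cyclic, of some order $k\le|G|$, and acts by $(z,w)\mapsto(\zeta z,\zeta^{-1}w)$.
The quotient has equation $z'w'=13^k$.

Thus $\cX_U$ is semistable and $\pi_3$ is \'etale in codimension one. It follows that $\pi_3^*\omega_{\cX_U}=\omega_{\cY_3}$, and $\cL=\omega_{\cX_U}$ by \eqref{eq:hodge}.
This sheaf is relatively ample because $\omega_{\cY_3}$ is. So the geometric fibers over $\cO_H$ are stable and have at most $3g-3$ nodes.
The minimal resolution is crepant and replaces each of them by at most $|G|$ nodes.
\end{proof}

\sssec{}
In both families, we denote by $\cX\to\Spec\cO_H$ the minimal resolution of $\cX_U$, and we keep the notation $\ol\cL$ for the pullback of the Hodge bundle.
In the cubic family, $\cX=\cX_U$ is smooth.
We write $\ol\omega_0$ and $\ol\omega_\Ar$ for $\omega_{\cX/\cO_H}$ with the norms attached to $ds_0^2$ and to the Arakelov metric, respectively.

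\section{Surfaces of slope four}\label{sec:proofs}

Here we assemble the previous results into the proofs of Theorems \ref{thm:smooth} and \ref{thm:quadratic}.

\ssec{The Chern numbers}

\sssec{}
The last ingredient says that the elliptic points are negligible. Its proof is given in Section \ref{ssec:technical}.

\begin{prop}\label{prop:elliptic}
In both families, $\pair{\ol\omega_0}{\ol\omega_0}=\pair{\ol\cL}{\ol\cL}+O(g)$.
\end{prop}

\begin{thm}\label{thm:chern}
In both families,
$$
\frac{\omega^2(\cX)}{[H:\Q]}=2(2g-2)\,\frac{\log D}n+O(g),\qquad\frac{\delta(\cX)}{[H:\Q]}=O(g).
$$
\end{thm}

\begin{proof}
The function $D^{s/2}\bigl(\pi^{-s/2}\Gamma(s/2)\bigr)^n\zeta_F(s)$ is invariant under $s\mapsto1-s$.
Taking logarithmic derivatives at $s=-1$ and using $n\le3$, we get
$$
-\frac{\zeta_F'(-1)}{\zeta_F(-1)}=\log D+\frac{\zeta_F'(2)}{\zeta_F(2)}+O(1)=\log D+O(1).
$$
Since $\deg_FL_U=[H:F]\,v$, Theorem \ref{thm:yuan} yields
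\begin{equation}\label{eq:L2}
\pair{\ol\cL}{\ol\cL}=\frac{2v}n\bigl(\log D+O(1)\bigr)=2(2g-2)\frac{\log D}n+O(g).
\end{equation}
In the second equality we used $m\log D\ll g$, from Corollary \ref{cor:sparse}.

By Propositions \ref{prop:bounded} and \ref{prop:metric}, the logarithm of the ratio of the norms of $\ol\omega_\Ar$ and $\ol\omega_0$ is bounded.
On each $X_\sigma$, both Chern forms have total variation $O(g)$. So \eqref{eq:change} gives
$$
\pair{\ol\omega_\Ar}{\ol\omega_\Ar}=\pair{\ol\omega_0}{\ol\omega_0}+O(g).
$$
Together with Proposition \ref{prop:elliptic} and \eqref{eq:L2}, this is the first formula.

For the second, each $\delta_\Fal(X_\sigma)$ is $O(g)$ by Propositions \ref{prop:bounded} and \ref{prop:delta}.
The finite places contribute nothing in the cubic family, by Proposition \ref{prop:smooth}.
In the quadratic family they contribute $O(g[H:F])$, by Proposition \ref{prop:13}.
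\end{proof}

\ssec{Proof of Theorem \ref{thm:smooth}}

Take the cubic family and $K=H$. The surface $\cX$ is smooth by Proposition \ref{prop:smooth}.
The estimates for $\omega^2$ and $\delta$ follow from Theorem \ref{thm:chern} and \eqref{eq:disc}.
By Corollary \ref{cor:sparse}, $\frac13\log D=\frac29\log g+O(1)$, which is the third estimate. Finally,
$$
\frac{c_1^2(\cX)}{c_2(\cX)}=\frac{4\log D+O(1)}{\log D+O(1)}\longrightarrow4 .
$$
This completes the proof. \qed

\ssec{Proof of Theorem \ref{thm:quadratic}}

Take the quadratic family. We have to descend $\cX$ from $H$ to $F$.

The center of $\BB_f^\times$ acts on $X_U$ by $F$-automorphisms, through the class group $\Cl(F)$.
The reduced norm of a central element is its square. So a class $c$ acts on the set of geometric components by multiplication by $c^2$, see \ref{sssec:unif}.
As the narrow class number is odd, this action is simply transitive.
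Hence the action of $\Cl(F)$ on the field of constants $H$ identifies it with $\Gal(H/F)$.

The action extends to the minimal regular model $\cX$, and defines a descent datum along the Galois \'etale cover $\Spec\cO_H\to\Spec\cO_F$.
Since $\cX$ is projective, we obtain an arithmetic surface $\cX_0$ over $F$ with $\cX_0\otimes\cO_H\simeq\cX$. It is smooth outside $\fq$.
Under this base change, $\omega^2$ and $\delta$ are multiplied by $[H:F]$.
Theorem \ref{thm:chern} thus gives $\omega^2(\cX_0)=2(2g-2)\log r+O(g)$ and $\delta(\cX_0)=O(g)$, while $g\asymp r^{3/2}$ by Corollary \ref{cor:sparse}. \qed

\ssec{The contribution of the elliptic points}\label{ssec:technical}

We still owe the proof of Proposition \ref{prop:elliptic}.
In the quadratic family, $\ol\cL$ and $\ol\omega_0$ are the same line bundle and their norms differ by the factor $2$, so \eqref{eq:change} suffices.
From now on we consider the cubic family.

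\sssec{}
We extend scalars to a finite extension $H'$ of $H$ over which the $m$ elliptic points are rational, and we regard these points as sections.
The surface remains smooth and the pairing $\pair{-}{-}$ is unchanged.

\begin{lem}\label{lem:height}
For every elliptic point $Q$, we have $\widehat\deg(\ol\cL|_Q)/[H':\Q]=O(\log D)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:CM}, Theorem \ref{thm:YZ} applies to $Q$, with $E=F(\sqrt{-1})$ or $E=F(\sqrt{-3})$.
Here $d_\BB=1$ and $d_{E/F}$ is $4^3$ or $3^3$. So it suffices to bound $L'(0,\eta)/L(0,\eta)$.

Let $\chi$ be the odd quadratic character of conductor $4$ or $3$, and let $\xi$ be a cubic character of conductor $f$ attached to $F$. Then
$$
L(s,\eta)=L(s,\chi)\,L(s,\chi\xi)\,L(s,\chi\bar\xi).
$$
The first factor does not depend on $F$.
Each of the other two characters $\theta$ is odd, primitive and not real, of conductor at most $4f$. The functional equation gives
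$$
-\frac{L'}{L}(0,\theta)=\frac{L'}{L}(1,\bar\theta)+\log f+O(1).
$$
Since $\bar\theta$ is not real, it has no exceptional zero, and $\frac{L'}L(1,\bar\theta)\ll\log f$ by \cite[Theorems 11.3 and 11.4]{MV}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:elliptic}]
The argument has three steps.

\medskip\noindent\emph{Step 1.}
On each model cone $C_e$, fix a rotation-invariant function that equals $|z|$ near the vertex, is smooth and positive elsewhere, and equals $1$ at distance $\geq1$ from the vertex.
For an elliptic point $Q$, transport this function to each complex fiber, extend it by $1$, and take it as $\|1_Q\|$.
This defines a smooth hermitian line bundle $\ol Q$. Put
$$
\ol\cR=\sum_Q(1-e_Q^{-1})\,\ol Q,\qquad\ol\cM=\ol\omega_0+\ol\cR .
$$
By Proposition \ref{prop:smooth}, $\ol\cM$ and $\ol\cL$ have the same underlying $\Q$-line bundle.
The ratio of their norms is constant outside the cones. Inside a cone it is a continuous positive function that depends only on $e_Q$.
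Both Chern forms have total variation $O(g)$ on each complex fiber. Hence \eqref{eq:change} gives
\begin{equation}\label{eq:M2}
\pair{\ol\cM}{\ol\cM}=\pair{\ol\cL}{\ol\cL}+O(g).
\end{equation}
In formula \eqref{eq:section} for $\pair{\ol\cM}{\ol Q}$, each integral is supported in one cone and depends only on $e_Q$. So Lemma \ref{lem:height} gives
\begin{equation}\label{eq:MQ}
\pair{\ol\cM}{\ol Q}=O(\log D),\qquad\pair{\ol\cM}{\ol\cR}=O(m\log D).
\end{equation}

\medskip\noindent\emph{Step 2.}
We bound $\pair{\ol\cR}{\ol\cR}$ from below.
For $Q\ne Q'$, the cones around $Q$ and $Q'$ are disjoint in every complex fiber. By \eqref{eq:section}, only the finite places contribute to $\pair{\ol Q{}'}{\ol Q}$, which is therefore $\ge0$.

The residue trivializes the restriction of $\omega+Q$ to $Q$, and at each infinite place the norm of this trivialization depends only on $e_Q$.
By \eqref{eq:section} again, $\pair{\ol\omega_0+\ol Q}{\ol Q}=O(1)$.
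Expanding $\pair{\ol\cM}{\ol Q}$, we find
$$
e_Q^{-1}\pair{\ol Q}{\ol Q}=\pair{\ol\omega_0+\ol Q}{\ol Q}+\sum_{Q'\ne Q}(1-e_{Q'}^{-1})\pair{\ol Q{}'}{\ol Q}-\pair{\ol\cM}{\ol Q}\ \ge\ -C\log D
$$
for an absolute constant $C$. Consequently $\pair{\ol\cR}{\ol\cR}\ge-3Cm\log D$.

\medskip\noindent\emph{Step 3.}
For the upper bound, put $s=\deg\cR/v$, so that $0\le s\le m/v\ll1$.
The bundle $\cR-s\cM$ has degree zero. The Hodge index theorem gives
$$
\pair{\ol\cR}{\ol\cR}\le2s\,\pair{\ol\cM}{\ol\cR}-s^2\pair{\ol\cM}{\ol\cM},
$$
and the right-hand side is $O(m\log D)$ by \eqref{eq:L2}, \eqref{eq:M2} and \eqref{eq:MQ}.
(The proof of \eqref{eq:L2} did not use the present proposition.) Altogether,
$$
\pair{\ol\omega_0}{\ol\omega_0}=\pair{\ol\cM}{\ol\cM}-2\pair{\ol\cM}{\ol\cR}+\pair{\ol\cR}{\ol\cR}=\pair{\ol\cL}{\ol\cL}+O(g+m\log D),
$$
and $m\log D\ll g$ by Corollary \ref{cor:sparse}.
\end{proof}

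\section{The case of the rational numbers}\label{sec:Q}

This last section proves Theorem \ref{thm:Q}. It uses Section \ref{sec:analysis}, but neither of the two height formulas.

\ssec{The curves}

\sssec{}
Let $B$ be the indefinite quaternion algebra over $\Q$ of discriminant $13\cdot37$, and $\cO_B$ a maximal order.
Let $N$ be a squarefree product of primes $>37$.
Consider the moduli stack over $\Z$ of abelian surfaces with a special $\cO_B$-action and a $\Gamma_0(N)$-structure, and let $\cX_N$ be its coarse space.

\begin{lem}
In every characteristic, the automorphism group of a geometric point of this stack is $\{\pm1\}$.
\end{lem}

\begin{proof}
An automorphism preserves the canonical polarization, so it has finite order.
The algebra of $B$-linear quasi-endomorphisms is $\Q$, an imaginary quadratic field, or a definite quaternion algebra.
Hence an automorphism other than $\pm1$ generates $E=\Q(\sqrt{-1})$ or $E=\Q(\sqrt{-3})$.

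Choose $\ell\in\{13,37\}$ different from the characteristic.
The rational Tate module is free of rank one over $B\otimes\Q_\ell$, so $E\otimes\Q_\ell$ embeds in the division algebra $(B\otimes\Q_\ell)^{\mathrm{op}}$.
But $\ell\equiv1\pmod{12}$, so $E\otimes\Q_\ell$ is not a field.
\end{proof}

\sssec{}\label{sssec:DR}
By the lemma, $\cX_N$ has the same \'etale local structure as the stack.
We may therefore apply to it the results of Drinfeld (\cite{BoCa}) and Buzzard (\cite[\S4]{Bu}):
\begin{itemize}
\item $\cX_N$ is an arithmetic surface over $\Q$, smooth outside $13\cdot37\cdot N$, with stable fibers;
\item for $p\mid N$, the projection $\pi:\cX_N\to\cX_{N/p}$ is finite flat of degree $p+1$, and \'etale away from $p$;
\item the fiber of $\cX_N$ at $p$ is the union of two copies $C,C'$ of the fiber of $\cX_{N/p}$, crossing transversally. The map $\pi$ is an isomorphism on $C$ and has degree $p$ on $C'$.
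\end{itemize}

\sssec{}
With their hyperbolic metrics, the surfaces $\cX_N(\C)$ are unramified covers of $\cX_1(\C)$, and they satisfy $\lambda_1\ge3/16$ (\cite{Vi2}).
So they form a bounded family.
Let $g_N$ be the genus, and let $\ol\omega_N$ be the dualizing sheaf of $\cX_N$ with the hyperbolic norm.

\ssec{Proof of Theorem \ref{thm:Q}}

\sssec{}
Fix $p\mid N$ and put $g'=g_{N/p}$, so that $g_N-1=(p+1)(g'-1)$.
The number of nodes at $p$ is
$$
n_p=g_N+1-2g'=(p-1)(g'-1).
$$
The map $\pi$ is \'etale at the generic point of $C$. Hence $\ol\omega_N=\pi^*\ol\omega_{N/p}+kC'$ for some integer $k$.
Taking degrees on $C$ gives $2g'-2+n_p=2g'-2+kn_p$, so $k=1$.

\sssec{}
The sheaf $\pi^*\omega_{N/p}$ has degree $p(2g'-2)$ on $C'$, and $\cO(C')$ has degree $-n_p$ on $C'$. Therefore
$$
\pair{\ol\omega_N}{\ol\omega_N}=(p+1)\pair{\ol\omega_{N/p}}{\ol\omega_{N/p}}+\bigl(2p(2g'-2)-n_p\bigr)\log p .
$$
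We divide by $2g_N-2$ and use induction on the number of prime factors of $N$.
Proposition \ref{prop:metric} and \eqref{eq:change} allow us to replace the hyperbolic norm by the Arakelov norm, and we obtain
$$
\frac{\omega^2(\cX_N)}{2g_N-2}=\sum_{p\mid N}\frac{3p+1}{2(p+1)}\log p+O(1).
$$
The fibers at $13$ and $37$ have at most $3g_N-3$ nodes each. By Proposition \ref{prop:delta} and the formula for $n_p$,
$$
\frac{\delta(\cX_N)}{2g_N-2}=\sum_{p\mid N}\frac{p-1}{2(p+1)}\log p+O(1).
$$

\sssec{}
It follows that
$$
\omega^2(\cX_N)-3\delta(\cX_N)=(2g_N-2)\Bigl(\sum_{p\mid N}\frac{2\log p}{p+1}+O(1)\Bigr).
$$
Take for $N$ the product of the primes $p$ with $37<p\le x$. For large $x$ we have $\delta(\cX_N)>0$.
By Mertens' theorem the sum is $2\log x+O(1)$, and by Chebyshev's bounds $\log g_N\asymp x$.
So the right-hand side is $4g_N\log\log g_N+O(g_N)$, as claimed. \qed

\end{document}
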